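\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\bL}{\mathbf L}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Spc}{\mathcal S}
\newcommand{\Sp}{\mathrm{Sp}}
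\newcommand{\op}{\mathrm{op}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\UCom}{\mathrm{UCom}}
\newcommand{\SpG}{\Sp_{\Gamma\textup{-gl}}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\colim}{colim}

\title{Spectral Mackey functors for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Schwede's global spectra, for the family of all compact Lie groups, are spectral Mackey functors on a geometrically defined Burnside $\infty$-category. Its morphisms are spans equipped with a self-map as in Dold's fixed point theory. The same holds for genuine $\Gamma$-spectra and $\Gamma$-global spectra, where $\Gamma$ is any compact Lie group. We also identify ultra-commutative monoids, again for all compact Lie groups, with space-valued Mackey functors on the category of finite spans.
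\end{abstract}

\maketitle

\section*{Introduction}

For a finite group $G$, a genuine $G$-spectrum is determined by its fixed point spectra together with the restrictions and transfers between them. This is a theorem of Guillou and May \cite{GM}. In the language of Barwick \cite{Bar}, it identifies genuine $G$-spectra with \emph{spectral Mackey functors}, that is, product-preserving functors from spans of finite $G$-sets to spectra; see also \cite[Appendix~A]{CMNN}. Lenz \cite{Len} proved the global counterpart. If one only retains the information at finite groups, then global spectra are spectral Mackey functors on a category of spans of finite groupoids, and ultra-commutative monoids are the corresponding space-valued Mackey functors. Cnossen, Lenz, and Linskens \cite{CLL1,CLL2} extended this to $\Gamma$-global homotopy theory, still with all groups finite.

Global spectra in the sense of Schwede \cite{Sch18} are indexed by all compact Lie groups. In this generality they have been described as a partially lax limit by Linskens, Nardin, and Pol \cite{LNP}, and by a universal property by Brink and Lenz \cite{BL}; see \cite{Blu,Cno} for other descriptions of genuine spectra for a fixed compact Lie group. To our knowledge, no description by spans has been available, either globally or for a fixed group of positive dimension. One obstacle is that a product of orbits need not be a finite union of orbits. A more serious one is that subgroups with infinite Weyl group contribute transfers that shift degrees. These rule out all effective Burnside categories of the kind used for finite groups, as we make precise in Proposition~\ref{prop:no-go}.

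In this paper we overcome both obstacles by equipping spans with one further piece of structure. A \emph{Dold span} from a compact Lie group $G$ to a compact Lie group $K$ consists of
\begin{itemize}
\item an equivariant Euclidean neighborhood retract $P$ with commuting actions of $G$ and $K$, the latter being free, and
\item an equivariant map $f\colon D\to P$ defined on an open subset of $P$, whose fixed point set is compact and which moves every other point out of its $K$-orbit.
\end{itemize}
Dold spans are composed like bisets, by the formula $(P\times_KP',f\times f')$. Letting them vary in families yields an $\infty$-category $\Aa_\gl$ whose objects are finite lists of compact Lie groups. The definition involves no spheres, stabilization, or group completion. The spans of finite groupoids in \cite{Len} correspond to the case in which $G$, $K$, and $P$ are finite and $f=\id$.

\begin{introthm}[Theorem~\ref{thm:main}]\label{intro:A}
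The $\infty$-category of global spectra, for the family of all compact Lie groups, is equivalent to $\Fun^\times(\Aa_\gl^\op,\Sp)$.

More generally, let $\Gamma$ be a compact Lie group and let $\Ff$ be any class of homomorphisms from compact Lie groups to $\Gamma$. Write $\Sp_\Ff$ for the localization of orthogonal $\Gamma$-spectra at the $\Ff$-equivalences, and $\Aa_\Ff$ for the $\infty$-category of Dold spans over $\Gamma$ between members of $\Ff$. Then
\[
\Sp_\Ff\simeq\Fun^\times(\Aa_\Ff^\op,\Sp)\qquad\text{and}\qquad\Sp_\Ff^{\ge0}\simeq\Fun^\times(\Aa_\Ff^\op,\Spc).
\]
\end{introthm}

Here $\Spc$ is the $\infty$-category of spaces and $\Fun^\times$ denotes functors preserving finite products. If $\Ff$ consists of the inclusions of closed subgroups, then $\Sp_\Ff$ is the $\infty$-category of genuine $\Gamma$-spectra. We thus obtain a Guillou--May theorem, and a recognition principle for equivariant infinite loop spaces, for every compact Lie group. If $\Ff$ consists of all homomorphisms, we obtain the $\Gamma$-global spectra of \cite{Sch22}.

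The more obvious candidate for a Burnside category uses only the \emph{finite} Dold spans, for which $P/K$ is finite and $f=\id$. The resulting $\infty$-category $\Aa^\fin$ does not model global spectra, but it is the right one for Lenz's second theorem:

\begin{introthm}[Theorem~\ref{thm:ucom}]\label{intro:B}
The $\infty$-category of ultra-commutative monoids, for the family of all compact Lie groups, is equivalent to $\Fun^\times((\Aa^\fin)^\op,\Spc)$.
\end{introthm}

We do not discuss multiplicative structures.

\subsection*{Related work}
Fiberwise self-maps of Euclidean neighborhood retracts were introduced as cycles for stable cohomotopy by Dold \cite{Dol74}, who showed that their concordance classes form the zeroth stable cohomotopy group of the base, and who constructed transfers from them \cite{Dol76}. Ulrich \cite{Ulr} developed the equivariant theory for compact Lie groups. Section~\ref{sec:index} is a space-level version of their theorem with coefficients in a classifying space, and the formula for the index is Dold's. What we add is the composition law and the proof that it is coherently the composition of stable maps. Adding structure to spans in order to capture further transfers is also the idea behind the framed correspondences of motivic homotopy theory \cite{EHKSY} and the non-equivariant Pontryagin--Thom theorem of Blakey and Keenan \cite{BK}. As in \cite{Len}, our proofs first reduce to a category of generators by Morita theory in the style of \cite{SS}.

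\subsection*{Outline}
Section~\ref{sec:spectra} contains the Morita argument and exhibits the category of generators as a localization of an explicit topological category $\Qq$. In Section~\ref{sec:burnside} we construct the Burnside category, and in Section~\ref{sec:index} we compute its mapping spaces. Section~\ref{sec:comparison} shows that it is the same localization of $\Qq$, which proves Theorem~\ref{intro:A}. Theorem~\ref{intro:B} is proved in Section~\ref{sec:ucom}.

\section{Global spectra}\label{sec:spectra}

Throughout, groups are compact Lie groups, homomorphisms are continuous, and representations are orthogonal and finite-dimensional. We tacitly take groups and representations from fixed sets of representatives. A sequence $V_0\subset V_1\subset\cdots$ of $G$-representations is \emph{exhaustive} if every $G$-representation embeds into some $V_n$. We write $\map$ for point-set mapping spaces and $\Map$ for mapping spaces in an $\infty$-category. Colimits of spaces are homotopy colimits.

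We fix a group $\Gamma$; for global spectra one takes $\Gamma=1$. A \emph{group over $\Gamma$} is a group $G$ with a homomorphism $G\to\Gamma$, through which $G$ acts on $\Gamma$ from either side. A \emph{list} is a finite family of groups over $\Gamma$.

\subsection{A reminder on \texorpdfstring{$\Gamma$}{Gamma}-global spectra}
An orthogonal $\Gamma$-spectrum $E$ is an orthogonal spectrum with a continuous $\Gamma$-action. For a group $G$ over $\Gamma$, we write $\pi_*^G(E)$ for the equivariant homotopy groups of the restriction of $E$ to $G$. Thus
\[
\pi_k^G(E)=\colim_n\pi_k\map_*^G(S^{V_n},E(V_n))
\]
for $k\ge0$ and any exhaustive sequence. Given a class $\Ff$ of groups over $\Gamma$, an \emph{$\Ff$-equivalence} is a map inducing isomorphisms on $\pi_*^G$ for all $G\in\Ff$. We write $\Sp_\Ff$ for the $\infty$-categorical localization at these maps, and $\Sp_\Ff^{\ge0}$ for the full subcategory on which $\pi_k^G$ vanishes for $k<0$ and $G\in\Ff$. For the class of all groups over $\Gamma$ we write $\SpG$. The localization functor inverts homotopy equivalences, so it factors through the $\infty$-category associated to the topological category of orthogonal $\Gamma$-spectra.

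\begin{constr}\label{constr:T}
Let $K$ be a group over $\Gamma$ with a faithful representation $W$. For an inner product space $V$, let $\bL(W,V)$ be the space of linear isometric embeddings and put
\[
\tilde B(W,V)=\bL(W,V)\times\Gamma,\qquad B(W,V)=\tilde B(W,V)/K,\qquad T_{K,W}(V)=S^V\wedge B(W,V)_+.
\]
Here $K$ acts freely and diagonally from the right. Left multiplication on $\Gamma$ makes $T_{K,W}$ an orthogonal $\Gamma$-spectrum, the suspension spectrum of the global classifying space of $K\to\Gamma$. It is freely generated by $S^W$ in level $W$:
\[
\map(T_{K,W},E)\cong\map_*^K(S^W,E(W)).
\]
The map corresponding to $\psi\colon S^W\to E(W)$ is given in level $V$ by
\begin{equation}\label{eq:free}
x\wedge[\iota,\gamma]\longmapsto\gamma\cdot E(\iota,x-\iota\iota^*x)\big(\psi(\iota^*x)\big),
\end{equation}
where $\iota^*$ is the adjoint of $\iota$, and $E(\iota,y)\colon E(W)\to E(V)$ is the structure map for $y\perp\iota(W)$. The identity of $T_{K,W}$ determines the \emph{tautological class} in $\pi_0^K(T_{K,W})$. Restricting embeddings defines \emph{projections} $T_{K,W\oplus W'}\to T_{K,W}$. Precomposition with these gives the transition maps in the colimit defining $\pi_*^K$.

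A \emph{pair} $(K,W)$ is a list $K=(K_j)$ with faithful representations $W_j$ of the $K_j$. For a pair, we define $\bL(W,V)$, $\tilde B(W,V)$, and $B(W,V)$ as disjoint unions over $j$, so that $T_{K,W}=\bigvee_jT_{K_j,W_j}$. Wedges of projections are again called projections.
\end{constr}

\begin{thm}[Schwede]\label{thm:schwede}
The $\infty$-category $\SpG$ is the localization of a cocomplete stable cofibration category. In particular, it is stable and cocomplete, wedges are coproducts, and every morphism is a point-set map followed by the inverse of a point-set equivalence. For a group $G$ over $\Gamma$ with a faithful representation $V$, evaluation at the tautological class is an isomorphism $\pi_0\Map(T_{G,V},E)\cong\pi_0^G(E)$. The objects $T_{G,V}$ are compact generators.
\end{thm}
\begin{proof}
See \cite[Appendix~A]{Sch22}, and \cite[Theorem~4.4.3]{Sch18} for $\Gamma=1$. For localizations of cofibration categories, see \cite[Chapter~7]{Cis}.
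\end{proof}

The projections preserve tautological classes, so they are equivalences in $\SpG$.

\subsection{Global spectra as product-preserving presheaves}
Let $\Tt\subset\SpG$ be the full subcategory spanned by the $T_{G,V}$ for all pairs $(G,V)$. Let $\Tt_\Ff\subset\Tt$ be spanned by the pairs whose groups lie in $\Ff$.

\begin{prop}\label{prop:morita}
Taking mapping spectra out of the objects of $\Tt_\Ff$ induces equivalences $\Sp_\Ff\simeq\Fun^\times(\Tt_\Ff^\op,\Sp)$ and $\Sp_\Ff^{\ge0}\simeq\Fun^\times(\Tt_\Ff^\op,\Spc)$.
\end{prop}
\begin{proof}
The restricted spectral Yoneda functor $\Phi\colon\SpG\to\Fun^\times(\Tt_\Ff^\op,\Sp)$ preserves limits, and it preserves colimits by compactness. Let $L$ be its left adjoint. As $\Tt_\Ff$ is additive, $\Omega^\infty$ identifies $\Fun^\times(\Tt_\Ff^\op,\Sp^{\ge0})$ with $\Fun^\times(\Tt_\Ff^\op,\Spc)$, see \cite[\S C.1.5]{SAG}.

The groups $\pi_k^G(T_{K,W})$ are colimits of equivariant stable homotopy groups of the $G$-manifolds $B(W,V_n)$, so they vanish for $k<0$. Hence, for $T\in\Tt_\Ff$, the functor $\Phi T$ takes connective values, and $\Omega^\infty\Phi T$ is represented by $T$. The Yoneda lemma gives
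\[
\Map(\Phi T,F)\simeq\Map(\Phi T,\tau_{\ge0}F)\simeq\Omega^\infty F(T).
\]
So the shifts of the objects $\Phi T$ generate the target under colimits, and the counit $L\Phi T\to T$ is an equivalence. The unit is therefore an equivalence on each $\Phi T$, and thus everywhere.

Having a fully faithful left adjoint, $\Phi$ is a localization at the maps it inverts. By Theorem~\ref{thm:schwede}, these are the $\Ff$-equivalences up to composition with equivalences. This gives the first equivalence, and the second follows by passing to connective objects.
\end{proof}

\subsection{The generators as a localization}
We will recognize localizations by the following form of the calculus of fractions; compare \cite[\S7.2]{Cis}.

\begin{lemma}\label{lemma:loc}
Let $F\colon\Cc\to\Dd$ be an essentially surjective functor of small $\infty$-categories that inverts a set $\Ww$ of morphisms. Suppose that every $x\in\Cc$ admits a tower $x=x_0\gets x_1\gets\cdots$ of maps in $\Ww$ such that
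\[
\colim_n\Map_\Cc(x_n,y)\to\colim_n\Map_\Dd(Fx_n,Fy)
\]
is an equivalence for all $y$. Then $F$ induces an equivalence $\bar F\colon\Cc[\Ww^{-1}]\to\Dd$.
\end{lemma}
\begin{proof}
Let $\gamma\colon\Cc\to\Cc[\Ww^{-1}]$ be the localization. On space-valued functors, $\gamma^*$ is fully faithful and has a left adjoint $\gamma_!$. Put $H=\colim_n\Map_\Cc(x_n,-)$. Then
\[
\gamma_!H\simeq\colim_n\Map(\gamma x_n,-)\simeq\Map(\gamma x,-).
\]
By assumption $H\simeq\gamma^*\Map_\Dd(Fx,\bar F-)$, so the counit gives $\gamma_!H\simeq\Map_\Dd(Fx,\bar F-)$. The resulting equivalence $\Map(\gamma x,-)\simeq\Map_\Dd(Fx,\bar F-)$ sends the identity to the identity. By the Yoneda lemma it is the map induced by $\bar F$.
\end{proof}

Let $\Qq$ be the $\infty$-category associated to the topological category whose objects are the pairs and whose morphism spaces are $\map(T_{G,V},T_{K,W})$.

\begin{prop}\label{prop:Q}
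For every group $G$ over $\Gamma$, every exhaustive sequence $(V_n)$ of faithful representations, and every orthogonal $\Gamma$-spectrum $E$, the map
\[
\colim_n\map(T_{G,V_n},E)\to\colim_n\Map(T_{G,V_n},E)
\]
is an equivalence. Consequently, $\Qq\to\Tt$ is a localization at the projections.
\end{prop}
\begin{proof}
On $\pi_k$ at the zero map, this is inverse to the isomorphism of Theorem~\ref{thm:schwede} for $\Omega^kE$. We may assume that $V_0$ contains a trivial summand $\R$. Splitting off the line $\iota(\R)$ from the sphere coordinate exhibits the tower $(T_{G,V_n})$ as the suspension of another tower. The map is therefore a loop map, and so it is an equivalence. Since sequential colimits commute with finite products, the same holds for lists $G$, and Lemma~\ref{lemma:loc} applies.
\end{proof}

\section{The Burnside category of compact Lie groups}\label{sec:burnside}

\subsection{A reminder on Euclidean neighborhood retracts}
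The spaces in this subsection are locally compact, separable, and metrizable. We will often use the Tietze--Gleason theorem: an equivariant map from a closed invariant subspace to a representation extends equivariantly.

\begin{defi}
Let $H$ be a group and $S$ an $H$-space. An $H$-space $P$ over $S$ is an \emph{$H$-ENR over $S$} if there are a representation $R$, an invariant open subset $N\subset S\times R$, and equivariant maps $i\colon P\to N$ and $r\colon N\to P$ over $S$ with $ri=\id$.
\end{defi}

One can arrange that $i(P)$ is closed in $S\times R$, by adding the reciprocal of an invariant distance to the complement of $N$ as a further coordinate. Note that $P\to S$ need not be a fibration.

\begin{lemma}\label{lemma:hilbert}
Let $K\subset H$ be a closed normal subgroup, $R$ an $H$-representation, and $R^\circ\subset R$ the open subset on which $K$ acts freely. Then the manifold $R^\circ/K$ embeds smoothly and equivariantly into an $H/K$-representation.
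\end{lemma}
\begin{proof}
For large $d$, the $K$-invariant polynomials on $R$ of degree at most $d$ generate all invariant polynomials. They form an $H/K$-representation, and evaluation maps $R/K$ properly and injectively to its dual. Every smooth invariant function factors smoothly through this map \cite{Schwarz}, so it is an immersion on $R^\circ/K$.
\end{proof}

\begin{lemma}\label{lemma:ENR}
\begin{enumerate}
\item Equivariant ENRs are closed under base change, invariant open subsets, and finite disjoint unions. An ENR over an ENR over $S$ is an ENR over $S$.
\item Let $P$ be an $H$-ENR over $S$, and let $K\subset H$ be a closed normal subgroup acting freely on $P$ and trivially on $S$. Then $P/K$ is an $H/K$-ENR over $S$.
\item In the situation of \textup{(2)}, let $H=G\times K$ and let $W$ be a $K$-representation. Then there is an equivariant map $P\to\bL(W,R')$ for some $G$-representation $R'$.
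\item Let $\tilde B$ be a closed smooth $(G\times K)$-manifold on which $K$ acts freely. Then $\tilde B$ is a $(G\times K)$-ENR over $B=\tilde B/K$. Moreover, there is an equivariant map $\tau$ from an invariant open neighborhood of $\{(e,[e])\}\subset\tilde B\times B$ to $\tilde B$ with $[\tau(e,b)]=b$ and $\tau(e,[e])=e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Only the last claim needs comment. If $r\colon N\to P$ is as in the definition and $N'\subset P\times R'$ is open, then $N'$ is a retract of the open set $(r\times\id)^{-1}(N')\subset S\times R\times R'$.

(2) As $N$ maps to $P$, the group $K$ acts freely on $N$. So $P/K$ is a retract of the open subset $N/K\subset S\times R^\circ/K$. By Lemma~\ref{lemma:hilbert} and the tubular neighborhood theorem, $R^\circ/K$ is an ENR over a point.

(3) Use Lemma~\ref{lemma:hilbert} to embed the total space of the $G$-vector bundle $R^\circ\times_KW\to R^\circ/K$ into a representation $R'$. The fiberwise derivative along the zero section is an equivariant map from $R^\circ$ to the space of injective linear maps $W\to R'$. Compose it with $P\to R^\circ$ and with the polar retraction $a\mapsto a(a^*a)^{-1/2}$.

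(4) Embed $\tilde B$ smoothly and equivariantly into a representation $R$. For $y\in R$ sufficiently close to an orbit $b$, let $\tau(y,b)$ be the point of $b$ nearest to $y$. This is a fiberwise neighborhood retraction for $\tilde B\subset R\times B$, and it restricts to the required map.
\end{proof}

\subsection{Spaces of families}
By a \emph{presheaf} we mean a contravariant pseudofunctor $X$ from compact polyhedra and continuous maps to groupoids. Its \emph{realization} is the space $|X|=\colim_{[n]\in\Delta^\op}X(\Delta^n)$. A \emph{concordance} between two maps $X\to Y$ is a natural map $X(S)\to Y(S\times[0,1])$ that restricts to them at $0$ and $1$, up to natural isomorphism.

\begin{lemma}\label{lemma:real}
\begin{enumerate}
\item Concordant maps have homotopic realizations.
\item Suppose that $\tilde X(S)$ is the groupoid of objects $x\in X(S)$ together with an element of a set of `structures on $x$', which is functorial under isomorphism and base change. Suppose that for all $m\ge0$ and $x\in X(\Delta^m)$, every compatible family of structures over the proper faces extends to a structure on $x$. Then $|\tilde X|\to|X|$ is an equivalence.
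\end{enumerate}
\end{lemma}
\begin{proof}
(1) Base change along the graphs of the simplicial maps $\Delta^n\to\Delta^1$ yields a simplicial homotopy.

(2) As a simplicial space, $X$ is the colimit of the representables $\Delta[n]$ mapping to it. Colimits are universal, so it suffices to show that each $\tilde X\times_X\Delta[n]\to\Delta[n]$ realizes to an equivalence. By assumption this is a trivial Kan fibration of simplicial sets.
\end{proof}

When applying (2), we write $\delta\colon\Delta^m\to[0,1]$ for the product of the barycentric coordinates. It vanishes exactly on $\partial\Delta^m$.

\begin{constr}\label{constr:cat}
Suppose we are given bicategories $\Cc_S$ with invertible $2$-cells and a fixed set of objects, together with coherent base change functors that are the identity on objects. Their nerves form a bisimplicial space
\[
([n],[k])\longmapsto\coprod_{x_0,\dots,x_k}\ \prod_{i=1}^k\Cc_{\Delta^n}(x_{i-1},x_i).
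\]
Realization commutes with finite products, so the colimit over $[n]$ is a Segal space. We call the associated $\infty$-category the \emph{realization} of $\Cc$. Its mapping spaces are the realizations of the presheaves $S\mapsto\Cc_S(x,y)$.
\end{constr}

\subsection{Dold spans}
We write the actions on a $(G\times K)$-space as a left $G$-action and a right $K$-action.

\begin{defi}\label{defi:span}
Let $G$ and $K$ be groups over $\Gamma$, and let $S$ be a compact polyhedron with trivial action. A \emph{Dold span} from $G$ to $K$ over $S$ consists of
\begin{enumerate}
\item a $(G\times K)$-ENR $P$ over $S$ on which $K$ acts freely,
\item an equivariant map $\ell\colon P\to\Gamma$, and
\item an equivariant map $f\colon D\to P$ over $S$, defined on an invariant open subset $D\subset P$,
\end{enumerate}
such that $Z=\{p\in D:f(p)\in pK\}$ is compact and pointwise fixed by $f$. No compatibility between $f$ and $\ell$ is required. Isomorphisms are equivariant homeomorphisms over $S$ preserving all structure.
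\end{defi}

With $M=P/K$, the first two items amount to a span of stacks $BG\gets M/\!/G\to BK$ over $B\Gamma$ with representable left leg. If $G$ and $K$ are subgroups of $\Gamma$, this is a span of $\Gamma$-spaces $\Gamma/G\gets\Gamma\times_GM\to\Gamma/K$.

\begin{constr}\label{constr:comp}
The composite of Dold spans $P$ from $G$ to $K$ and $P'$ from $K$ to $L$ is the balanced product $(P\times_SP')/K$ with
\[
\ell[p,p']=\ell(p)\ell(p')\qquad\text{and}\qquad f[p,p']=[fp,fp']\quad\text{for $p\in D$, $p'\in D'$}.
\]
It is an ENR by Lemma~\ref{lemma:ENR}, and $L$ acts freely on it. Suppose that $[fp,fp']\in[p,p']L$. Then $fp\in pK$, so $fp=p$. As $K$ acts freely on $P$, it follows that $fp'\in p'L$, so $fp'=p'$. Thus the relevant subset of the composite is $(Z\times_SZ')/K$, which is compact and pointwise fixed.

The identity of $G$ is $S\times G$ with $f=\id$ and $\ell$ the structure homomorphism. A Dold span between lists is a matrix of Dold spans, and these are composed by matrix multiplication with disjoint union as the sum. The canonical isomorphisms between iterated balanced products yield a bicategory for each $S$, compatibly with base change.
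\end{constr}

\begin{defi}
The \emph{Burnside category} $\Aa$ over $\Gamma$ is the realization of these bicategories. We write $\Aa_\Ff$ for the full subcategory of lists of members of $\Ff$. For $\Gamma=1$ we write $\Aa_\gl=\Aa$.
\end{defi}

\begin{ex}\label{ex:spans}
A homomorphism $G\to K$ over $\Gamma$ gives the Dold span $P=K$ with $f=\id$. A closed subgroup $H\subset G$ gives the Dold span $P=G$ from $G$ to $H$ with $f=\id$. These are the restriction and the transfer.

The latter span can be deformed. Let $\mathfrak w$ be the $H$-fixed part of an invariant complement to $\mathfrak h$ in $\mathfrak g$; its dimension $d$ is that of the Weyl group of $H$. Let $\Omega\subset\mathfrak w$ be a small open ball around $0$. Then $\Omega\times G$ with $f(\xi,g)=(\xi,g\exp\xi)$ is a Dold span over the sphere $\mathfrak w\cup\{\infty\}$, with $Z=\{0\}\times G$. It defines a class in $\pi_d\Map_\Aa(G,H)$, based at the empty span. This is how the self-maps produce transfers that shift degrees.
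\end{ex}

\subsection{Why ordinary spans do not suffice}
The theorems for finite groups use Barwick's categories $A^{\mathrm{eff}}(\Cc,\Cc_\dagger,\Cc)$ of spans $X\gets Y\to X'$ whose right leg lies in $\Cc_\dagger$, where $\Cc$ consists of finite $G$-sets or of finite groupoids. No other choice of $\Cc$ of this shape works once the circle group $\T$ is present.

\begin{prop}\label{prop:no-go}
Let $\Cc$ be the finite coproduct completion of a small $\infty$-category, and assume that it has a terminal object $1$. Let $(\Cc,\Cc_\dagger,\Cc)$ be a disjunctive triple in the sense of \cite[Definition~5.2]{Bar}, and let $\Ff$ contain a homomorphism $\T\to\Gamma$. Then there is no equivalence
\[
\Fun^\times(A^{\mathrm{eff}}(\Cc,\Cc_\dagger,\Cc),\Sp)\simeq\Sp_\Ff
\]
under which evaluation at $1$ is corepresented by the sphere spectrum $\mathbb S$, while evaluation at some object $X$ becomes the functor of $\T$-fixed points.
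\end{prop}
\begin{proof}
Otherwise $\mathbb S^\T$ is the group completion of the space of spans from $1$ to $X$, that is, of maps $Y\to X$ in $\Cc_\dagger$ under disjoint union. This $E_\infty$-monoid is free on the space $C$ of such maps with $Y$ connected, so $\mathbb S^\T\simeq\Sigma^\infty_+C$. On the other hand, the tom Dieck splitting \cite[V.11]{LMS} reads
\[
\mathbb S^\T\simeq\mathbb S\oplus\bigoplus_{n\ge1}\Sigma\Sigma^\infty_+B(\T/C_n).
\]
Comparing $\pi_0$ shows that $C$ is connected. It is therefore the component of the inclusion of a connected summand of $X$. This inclusion is a monomorphism, so $C$ is contractible. But $\pi_1(\mathbb S^\T)$ is infinite.
\end{proof}

\section{Dold spans vs.\ stable maps}\label{sec:index}

In this section we fix a group $G$ over $\Gamma$ and a pair $(K,W)$. We treat the list $K=(K_j)$ like a single group: a $K$-space is a disjoint union $P=\coprod_jP_j$ of $K_j$-spaces, equivariant maps respect the decomposition, and $P/K=\coprod_jP_j/K_j$.

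\subsection{Twisted spans}
For the comparison of compositions we need a more general kind of span.

\begin{defi}
Let $V$ be a $G$-representation, with trivial $K$-action. A \emph{$V$-twisted Dold span} over $S$ consists of a $K$-free $(G\times K)$-ENR $P$ over $S\times V$, equivariant maps $\ell\colon P\to\Gamma$ and $w\colon P\to V$, and an equivariant map $f\colon D\to P$ over $S\times V$ defined on an invariant open subset. We require that
\[
Z=\{p\in D:f(p)\in pK\text{ and }w(p)=0\}
\]
be compact and pointwise fixed by $f$. We write $X_V(S)$ for the groupoid of these, $M=P/K$, and $\bar f\colon D/K\to M$ for the induced map.
\end{defi}

Thus $|X_0|=\Map_\Aa(G,K)$. There are \emph{stabilization maps} $X_V\to X_{V\oplus V'}$, which send $P$ to $P\times V'$ with $f\times\id$ and $w\times\id$.

\begin{defi}
Let $Y_V(S)$ be the set of triples $(O,w,c)$, where $O\subset S\times V$ is an invariant open subset and $w\colon O\to V$ and $c\colon O\to B(W,V)$ are $G$-maps such that $w^{-1}(0)$ is compact. Let $Q_V(S)\subset Y_V(S)$ consist of the triples for which $w$ is proper. Stabilization replaces $O$ by $O\times V'$ and $w$ by $w\times\id$, and composes $c$ with the inclusion $V\subset V\oplus V'$.
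\end{defi}

The space $T_{K,W}(V)$ is the one-point compactification of $V\times B(W,V)$, and $B(W,V)$ is compact. Hence $Q_V$ is represented by $\map_*^G(S^V,T_{K,W}(V))$, compatibly with stabilization.

A triple $(O,w,c)$ defines a $V$-twisted Dold span with $P=c^*\tilde B(W,V)$ and $f=\id_P$. It is an ENR by Lemma~\ref{lemma:ENR}. The projection to $\tilde B(W,V)$ has components $\iota\colon P\to\bL(W,V)$ and $\ell\colon P\to\Gamma$. We obtain maps $Q_V\subset Y_V\to X_V$ that commute with stabilization. The goal of this section is:

\begin{thm}\label{thm:index}
\begin{enumerate}
\item Every stabilization map $|X_V|\to|X_{V\oplus V'}|$ is an equivalence.
\item For every exhaustive sequence $(V_n)$, the map $\colim_n|Q_{V_n}|\to\colim_n|X_{V_n}|$ is an equivalence.
\end{enumerate}
\end{thm}

We begin by removing the properness condition.

\begin{lemma}\label{lemma:QY}
The inclusion $|Q_V|\to|Y_V|$ is an equivalence.
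\end{lemma}
\begin{proof}
Let $Y'(S)$ consist of the elements of $Y_V(S)$ together with a compactly supported invariant continuous function $\lambda\colon O\to[0,\infty)$ that is positive on $w^{-1}(0)$. Such functions always exist. Given one over $\partial\Delta^m$, extend it to a non-negative invariant function with compact support in $O$ and add $\delta\lambda_1$, where $\lambda_1$ is any admissible function over $\Delta^m$. By Lemma~\ref{lemma:real}(2), the forgetful map $|Y'|\to|Y_V|$ is an equivalence.

Define $u\colon Y'\to Q_V$ by passing to $(\{\lambda>0\},w/\lambda,c)$. The map $w/\lambda$ is proper, because the preimage of the closed ball of radius $a$ is the compact set $\{x\in\operatorname{supp}\lambda:|w(x)|\le a\lambda(x)\}$. The composite of $u$ with the inclusion is concordant to the forgetful map via $w/(t\lambda+1-t)$, defined where the denominator is positive. So $|u|$ has a left inverse.

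Define $s\colon Q_V\to Y'$ by $\lambda=\max(0,1-|w|)$. Then $us$ is concordant to the identity via the proper map $w/(1-t|w|)$, again defined where the denominator is positive. So $|u|$ is an equivalence, and the claim follows.
\end{proof}

Combining this with Proposition~\ref{prop:Q}, we see that for every exhaustive sequence $(U_n)$ the space $\colim_n|Y_{U_n}|$ is a mapping space in $\SpG$, and in particular a loop space. Since projections are equivalences in $\SpG$, we also see that
\begin{equation}\label{eq:universe}
\colim_n|Y_{U_n}|\xrightarrow{\ \simeq\ }\colim_n|Y_{U_n\oplus V'}|\qquad\text{for every $V'$}.
\end{equation}

\subsection{Presentations}

\begin{defi}
Let $U$ be a $G$-representation. A \emph{presentation in $U$} of a $V$-twisted Dold span consists of an invariant open subset $N\subset S\times V\times U$, $G$-maps $i\colon M\to N$ and $r\colon N\to M$ over $S\times V$ with $ri=\id$, and an equivariant map $\iota\colon P\to\bL(W,V\oplus U)$. We write $X_V^U$ for the presheaf of $V$-twisted Dold spans with a presentation in $U$.
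\end{defi}

A presentation in $U$ gives one in $U\oplus U'$, namely $(N\times U',(i,0),r\circ\pr,\iota)$. It also gives a presentation of the stabilization $P\times V'$, by taking products with $V'$. For the rest of this section we fix an exhaustive sequence $(U_k)$ and put $X_V^\infty=\colim_kX_V^{U_k}$.

\begin{prop}\label{prop:pres}
The forgetful map $|X_V^\infty|\to|X_V|$ is an equivalence.
\end{prop}
\begin{proof}
We check the hypothesis of Lemma~\ref{lemma:real}(2) for a twisted span $P$ over $\Delta^m$. Compatible presentations over the proper faces glue to a presentation $(N,i,r,\iota)$ over $\partial\Delta^m$ in some $U=U_k$. It suffices to extend it over $\Delta^m$ after passing to $U\oplus R$ for some $R$. We write $\pi$ for all projections to $\Delta^m\times V$.

By Lemma~\ref{lemma:ENR}, we can choose $R$ with equivariant maps $\iota_1\colon P\to\bL(W,R)$ and $j\colon M\to R$ such that $(\pi,j)\colon M\to\Delta^m\times V\times R$ is a closed embedding admitting a fiberwise equivariant retraction $r_1\colon N_1\to M$ from an invariant open neighborhood.

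Extend $\iota$ to an equivariant map $b\colon P\to\Hom(W,V\oplus U)$. Then $(b,\delta\iota_1)$ takes values in the injective linear maps $W\to V\oplus U\oplus R$. The polar retraction turns it into the required extension of $\iota$.

Let $N_0\subset\Delta^m\times V\times U$ be the union of $N$ and the part over the interior of $\Delta^m$. It is open and contains $N$ as a closed subset. Extend $i$ to a $G$-map $a\colon M\to N_0$ over $\Delta^m\times V$, and extend $jr$ to a $G$-map $h\colon N_0\to R$. Put
\[
i'=(a,\,j-ha)\colon M\to N_0\times R.
\]
Over the boundary this is $(i,0)$. Its composite with $(x,y)\mapsto(\pi x,y+hx)$ is $(\pi,j)$, so $i'$ is a closed embedding. There is therefore a $G$-map $\theta\colon N_0\times R\to R$ such that $\theta i'=j$ and such that $\theta=jr\circ\pr$ on $N\times R$; these prescriptions agree on the intersection of the two closed subsets. Put
\[
N'=(\pi,\theta)^{-1}(N_1),\qquad r'=r_1\circ(\pi,\theta).
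\]
Then $N'$ is an open set containing $i'(M)$, and $r'i'=\id$. Over the boundary, $N'$ is $N\times R$ and $r'$ is $r\circ\pr$.
\end{proof}

\subsection{The index}
Given a presentation, we view $M$ as a subspace of $N$. Two points of $S\times V\times U$ with the same image in $S\times V$ have a difference in $U$.

\begin{constr}
The \emph{index} $\ind\colon X_V^U\to Y_{V\oplus U}$ sends a presented span to the triple
\[
O=r^{-1}(D/K),\qquad x\longmapsto\big(w(rx),\,x-\bar frx\big)\in V\oplus U,\qquad c=[\iota,\ell]\circ r.
\]
The zero set of the middle map is $Z/K$, which is compact. The index commutes with enlarging $U$ and with stabilization in $V$.

We also define $\sigma\colon Y_{V\oplus U}\to X_V^U$. Given $(O,(w_V,w_U),c)$, let $P=c^*\tilde B(W,V\oplus U)$, now viewed as an ENR over $S\times V$. It has tautological maps $\iota$ and $\ell$, and we present $M=O$ by $N=O$ and $i=r=\id$. Put
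\[
w=w_V,\qquad\bar f(x)=x-w_U(x),\qquad f(x,e)=\big(\bar fx,\tau(e,c(\bar fx))\big),
\]
where $\tau$ is a fixed choice of the map from Lemma~\ref{lemma:ENR}(4), and $D$ is the open set on which the formula makes sense. Then $Z/K$ is the zero set of $(w_V,w_U)$, and $f$ fixes $Z$ pointwise.
\end{constr}

\begin{lemma}\label{lemma:conc}
Let $q\colon X_V^U\to X_V$ be the forgetful map. After realization, there are homotopies $\ind\circ\sigma\simeq\id$ and $q\circ\sigma\circ\ind\simeq q$.
\end{lemma}
\begin{proof}
The map $\ind\circ\sigma$ restricts a triple to a naturally defined open neighborhood $O'\subset O$ of its zero set. The open set $O\times[0,1)\cup O'\times[0,1]$ provides a concordance to the identity.

For the second claim we use three kinds of concordances between twisted spans. In each of them, $w$ and $\ell$ are pulled back from $P$.

\emph{Shrinking.} We may replace $P$ and $D$ by invariant open neighborhoods $P'$ and $D'\subset P'\cap f^{-1}(P')$ of $Z$. A concordance is given by $P\times[0,1)\cup P'\times[0,1]$, with $f\times\id$ defined on $D\times[0,1)\cup D'\times[0,1]$.

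\emph{Changing the lift.} Suppose that $f,f'\colon D\to P$ both make $P$ into a twisted span and induce the same $\bar f$. Then $f'(p)=f(p)\kappa(p)$ for a continuous map $\kappa\colon D\to K$ satisfying $\kappa(gpk)=k^{-1}\kappa(p)k$ and $\kappa|_Z=1$. Shrink $D$ to the preimage of a fixed conjugation-invariant open neighborhood of $1$ on which the logarithm is defined. Then $f(p)\exp(t\log\kappa(p))$ is a concordance from $f$ to $f'$.

\emph{Thickening.} We may replace $P$ by $P\times(-1,1)$ with the map $(p,s)\mapsto(fp,0)$. A concordance is given by the same formula on
\[
\{(p,s,t)\in P\times(-1,1)\times[0,1]:|s|\le t\}.
\]
This is an ENR, because $s\mapsto\max(-t,\min(s,t))$ is a fiberwise retraction onto it.

Now consider a presented span $P$. Let $\hat P=\{(x,p)\in N\times P:rx=[p]\}$, with $w$ and $\ell$ pulled back from $P$, and with $\hat f(x,p)=(\bar frx,fp)$ for $p\in D$. This space is a base change of $\tilde B\to B$ to $N$, so it is a twisted span. The span $q\sigma(\ind P)$ is naturally isomorphic to the part of $\hat P$ over $r^{-1}(D/K)$, except that its self-map is another lift of $\bar fr$, defined on a smaller neighborhood of $Z$. So the two are related by shrinking and changing the lift. It remains to relate $\hat P$ to $P$.

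Consider the space
\[
C=M\times\R\ \cup\ N\times[1,\infty)\ \subset\ N\times\R.
\]
We claim that it is a $G$-ENR over $S\times V$. For $(x,s)\in N\times\R$ put $\epsilon=\min(|x-rx|,\max(0,1-s))$. Move $x$ towards $rx$ along the straight line by the distance $\epsilon$, and replace $s$ by $s+\epsilon$. This defines a continuous fiberwise $G$-map $\rho\colon N\times\R\to S\times V\times U\times\R$ that is the identity on $C$. Each value of $\rho$ either lies in $M\times\R$ or has last coordinate at least $1$. So $\rho$ retracts the open set $\rho^{-1}(N\times\R)$ onto $C$, which proves the claim.

It follows as for $\hat P$ that $\{(x,s,p)\in C\times P:rx=[p]\}$ is an ENR. For $t\in[0,2]$, equip it with the self-map
\[
f_t(x,s,p)=(\bar frx,\,t,\,fp)\qquad(p\in D).
\]
This is a twisted span over $S\times[0,2]$, whose compact subset is a copy of $Z\times[0,2]$, embedded by $s=t$. At $t=0$ it shrinks to the part with $|s|<1$, which is the thickening of $P$. At $t=2$ it shrinks to the part with $|s-2|<1$, which is the thickening of $\hat P$.

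All these concordances are natural with respect to isomorphisms of presented spans and to base change, so Lemma~\ref{lemma:real}(1) applies.
\end{proof}

\begin{prop}\label{prop:ind}
The index $|X_V^\infty|\to\colim_k|Y_{V\oplus U_k}|$ is an equivalence.
\end{prop}
\begin{proof}
Every map from a finite complex to either colimit, and every homotopy between such maps, factors through a finite stage. At each stage, $q$ factors through the index up to homotopy by Lemma~\ref{lemma:conc}. In the colimit, $q$ is an equivalence by Proposition~\ref{prop:pres}. Hence the index is injective on $\pi_0$ and on homotopy groups at all basepoints.

As $\ind\circ\sigma\simeq\id$, every map from a finite complex to the target lifts up to free homotopy. In particular, the index is bijective on $\pi_0$. Now let $x\in|X_V^\infty|$ and let $\beta$ be a map from $S^n$, $n\ge1$, to the target, based at $\ind(x)$. A lift of $\beta$ up to free homotopy lands in the component of $x$, so we may take it to be based at $x$. The target is a loop space, so its fundamental groups act trivially on its homotopy groups. The image of the lift is therefore based homotopic to $\beta$.
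\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Propositions~\ref{prop:pres} and~\ref{prop:ind} provide equivalences
\begin{equation}\label{eq:zigzag}
|X_V|\xleftarrow{\ \simeq\ }|X_V^\infty|\xrightarrow{\ \simeq\ }\colim_k|Y_{V\oplus U_k}|
\end{equation}
that commute with stabilization in $V$. So (1) follows from \eqref{eq:universe}.

The map $Y_V\to X_V$ lifts to $X_V^0$ by taking $N=O$ and $i=r=\id$. This lift commutes with stabilization, and its composite with the index is the identity of $Y_V$. Hence \eqref{eq:zigzag} identifies $\colim_n|Y_{V_n}|\to\colim_n|X_{V_n}|$ with the stabilization map
\[
\colim_n|Y_{V_n}|\to\colim_k\colim_n|Y_{V_n\oplus U_k}|.
\]
This is an equivalence by \eqref{eq:universe}, so (2) follows from Lemma~\ref{lemma:QY}.
\end{proof}

\section{Spectral Mackey functors vs.\ global spectra}\label{sec:comparison}

We now know that $\Aa$ and $\Tt$ have equivalent mapping spaces. The index depends on choices and does not strictly respect composition, so it does not directly give a functor. Instead, we embed $\Qq$ and $\Aa$ into a common $\infty$-category.

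\subsection{Composing twisted spans}

\begin{constr}\label{constr:E}
We define bicategories $\Ee_S$ whose objects are the lists $G$ and the pairs $(G,V)$. There are no morphisms from lists to pairs. If $G$ is a single group, we put
\[
\Ee_S(G,K)=X_0(S),\qquad\Ee_S((G,V),K)=X_V(S),\qquad\Ee_S((G,V),(K,W))=Q_V(S),
\]
and for general $G$ we take the product over its members. Here we view an element of $Q_V(S)$ as a twisted span $P$ with $f=\id$, together with the map $\iota\colon P\to\bL(W,V)$, $p\mapsto\iota_p$. Such data have no non-trivial automorphisms, and we replace the set $Q_V(S)$ by the equivalent groupoid of all data isomorphic to these.

To treat all cases at once, we assign the zero representation to an object that is a list. Then every morphism has maps $\iota$, $\ell$, $w$, $f$, and a projection $v\colon P\to V$. Let $P$ be a morphism with target $(K,W)$ and $P'$ a morphism with source $(K,W)$. Their composite is
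\[
\{(p,p')\in P\times_SP':\iota_p^*w(p)=v(p')\}/K
\]
with the structure maps
\begin{gather*}
v[p,p']=v(p),\qquad\iota_{[p,p']}=\iota_p\iota_{p'},\qquad\ell[p,p']=\ell(p)\ell(p'),\qquad f[p,p']=[fp,fp'],\\
w[p,p']=\iota_pw(p')+(1-\iota_p\iota_p^*)w(p).
\end{gather*}
\end{constr}

\begin{lemma}\label{lemma:E}
This defines bicategories, compatibly with base change. Their realization $\Ee$ contains $\Aa$ and $\Qq$ as the full subcategories of lists and of pairs.
\end{lemma}
\begin{proof}
Before dividing by $K$, the composite is the base change of $P'\to S\times W$ to $P$. So the composite is an ENR over $S\times V$ by Lemma~\ref{lemma:ENR}.

If the middle object is a list, then $W=0$ and $w[p,p']=w(p)$, and the argument of Construction~\ref{constr:comp} shows that the composite is a twisted span.

Suppose that the middle object is a pair. Then $f$ is the identity on $P$ and preserves $v$ on $P'$, so $f[p,p']$ is well defined. The two summands of $w[p,p']$ are orthogonal. Hence the subset that has to be compact consists of the $[p,p']$ with $p'\in Z'$ and $w(p)=\iota_pv(p')$. It is pointwise fixed by $f$. It is compact because $v$ is bounded on $Z'$ and $w\colon P\to V$ is proper. If the target is a pair as well, then comparison with \eqref{eq:free} shows that our formulas describe the composite of the corresponding maps of orthogonal $\Gamma$-spectra. In particular, the composite again lies in $Q_V(S)$.

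We have $\iota_{[p,p']}^*w[p,p']=\iota_{p'}^*w(p')$. So both bracketings of a triple composite are canonically the quotient of
\[
\{(p,p',p''):\iota_p^*w(p)=v(p'),\ \iota_{p'}^*w(p')=v(p'')\}\subset P\times_SP'\times_SP''
\]
by the two middle groups. In both cases $w$ is given by
\[
\iota_p\iota_{p'}w(p'')+\iota_p(1-\iota_{p'}\iota_{p'}^*)w(p')+(1-\iota_p\iota_p^*)w(p),
\]
and the other structure maps visibly agree. The identity of $(G,V)$ is $S\times V\times G$, with diagonal left action, with $v=w$ the projection, and with $\iota_{(s,x,g)}$ and $\ell(s,x,g)$ the images of $g$. The associativity, unit, and base change isomorphisms are all induced by the canonical isomorphisms of fiber products and balanced products, so they are coherent.
\end{proof}

\subsection{The comparison}

\begin{thm}\label{thm:AT}
There is an equivalence $\Aa\simeq\Tt$ that sends a list $G$ to $T_{G,V}$, for any faithful $V$.
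\end{thm}
\begin{proof}
Forgetting $\iota$ from the identity of $(G,V)$ gives a morphism $e_{G,V}\colon(G,V)\to G$ in $\Ee$. The formulas of Construction~\ref{constr:E} yield canonical identifications of the following maps:
\begin{enumerate}
\item precomposition with $e_{G,V}$ is the stabilization $X_0\to X_V$;
\item precomposition with a projection $(G,V\oplus V')\to(G,V)$ is the stabilization $X_V\to X_{V\oplus V'}$, and likewise for $Q_V$;
\item postcomposition with $e_{K,W}$ is the map $Q_V\to X_V$ of Section~\ref{sec:index}.
\end{enumerate}
For instance, the projection is $S\times(V\oplus V')\times G$ with $v=w$ and with $\iota_{(s,x,g)}$ the composite of $g$ and the inclusion of $V$. Each point of its composite with $P'$ has a unique representative with $g=1$, and this identifies the composite with $P'\times V'$.

By (1) and Theorem~\ref{thm:index}(1), the inclusion $\Aa\subset\Ee$ has a left adjoint, with unit $e_{G,V}$ at $(G,V)$. Let $\Lambda\colon\Qq\to\Aa$ be its restriction. It is essentially surjective, and it inverts the projections by (2) and Theorem~\ref{thm:index}(1). Naturally in $x\in\Qq$, the map
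\[
\Map_\Qq(x,(K,W))\xrightarrow{\ \Lambda\ }\Map_\Aa(\Lambda x,K)\simeq\Map_\Ee(x,K)
\]
is postcomposition with $e_{K,W}$. By (2), (3), and Theorem~\ref{thm:index}(2), it becomes an equivalence in the colimit over the tower given by any exhaustive sequences. So $\Lambda$ is a localization at the projections by Lemma~\ref{lemma:loc}. The same holds for $\Qq\to\Tt$ by Proposition~\ref{prop:Q}.
\end{proof}

\begin{thm}\label{thm:main}
For every compact Lie group $\Gamma$ and every class $\Ff$ of groups over $\Gamma$, there are equivalences
\[
\Sp_\Ff\simeq\Fun^\times(\Aa_\Ff^\op,\Sp)\qquad\text{and}\qquad\Sp_\Ff^{\ge0}\simeq\Fun^\times(\Aa_\Ff^\op,\Spc).
\]
The spectral Mackey functor associated to $E$ sends $G\in\Ff$ to the $G$-fixed point spectrum of $E$, with homotopy groups $\pi_*^G(E)$.
\end{thm}
\begin{proof}
Theorem~\ref{thm:AT} restricts to $\Aa_\Ff\simeq\Tt_\Ff$. Now apply Proposition~\ref{prop:morita} and Theorem~\ref{thm:schwede}.
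\end{proof}

\begin{rk}
By the proof of Theorem~\ref{thm:index}, the equivalence $\Aa\simeq\Tt$ sends a Dold span to the index of any presentation. For the span $P=G$ of Example~\ref{ex:spans}, presented by a tubular neighborhood of $G/H$ in $U$, the index is $x\mapsto x-rx$. This is the Pontryagin--Thom construction that defines the usual transfer from $H$ to $G$.
\end{rk}

\section{Finite spans vs.\ ultra-commutative monoids}\label{sec:ucom}

In this section $\Gamma=1$. We call a Dold span over $S$ \emph{finite} if $P/K\to S$ is a finite covering and $f=\id_P$. Finite spans are closed under composition and base change, so Construction~\ref{constr:cat} yields an $\infty$-category $\Aa^\fin$ with a functor to $\Aa_\gl$. Since coverings of simplices are trivial, the mapping space in $\Aa^\fin$ between finite groups $G$ and $K$ is the groupoid of finite $K$-free bisets, as in \cite[Section~2]{Len}.

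\subsection{A reminder on ultra-commutative monoids}
An ultra-commutative monoid is a commutative monoid $R$ for the box product of orthogonal spaces. A map is a global equivalence if it induces equivalences on $\colim_nR(V_n)^G$ for all groups $G$ and exhaustive sequences $(V_n)$. We write $\UCom$ for the localization. We use the following facts from \cite[\S2.1]{Sch18}, in particular Proposition~2.1.7 and Theorem~2.1.15 there.

The global equivalences are part of a topological model structure whose cofibrations are h-cofibrations of orthogonal spaces. For fibrant $R$, the maps $R(V)^G\to R(V\oplus V')^G$ are weak equivalences whenever $V$ is faithful and non-zero. Geometric realizations are computed in orthogonal spaces. Finally, let $(K,W)$ be a possibly infinite family of groups with non-zero faithful representations. The free ultra-commutative monoid $\PP_{K,W}$ on $B(W,-)$ is cofibrant, it corepresents $R\mapsto\prod_jR(W_j)^{K_j}$, and
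\begin{equation}\label{eq:P}
\PP_{K,W}(V)=\coprod_{(m_j)}\bL\Big(\bigoplus_jW_j^{m_j},V\Big)\Big/\prod_j\Sigma_{m_j}\wr K_j,
\end{equation}
where almost all $m_j$ vanish. This is the space of finite subsets of $B(W,V)$ whose members have pairwise orthogonal images.

\subsection{The comparison}

\begin{prop}\label{prop:fin}
The $\infty$-category $\Aa^\fin$ is equivalent to the full subcategory of $\UCom$ spanned by the $\PP_{K,W}$ for finite families $(K,W)$.
\end{prop}
\begin{proof}
Let $\Qq^\fin$ be the topological category of these $\PP_{K,W}$. As before, we have projections $\PP_{G,V\oplus V'}\to\PP_{G,V}$. They induce equivalences on maps into fibrant objects, so they are global equivalences. For an exhaustive sequence, the map
\[
\colim_nR(V_n)^G=\colim_n\map(\PP_{G,V_n},R)\to\colim_n\Map_\UCom(\PP_{G,V_n},R)
\]
is an equivalence for fibrant $R$. Both sides invert global equivalences, so it is an equivalence for all $R$. By Lemma~\ref{lemma:loc}, the subcategory in question is the localization of $\Qq^\fin$ at the projections.

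By \eqref{eq:P}, a map $S\to\PP_{K,W}(V)^G$ is the same, up to unique isomorphism, as a finite Dold span $P$ over $S$ with an equivariant map $\iota\colon P\to\bL(W,V)$ under which different $K$-orbits in the same fiber have orthogonal images. Composition in $\Qq^\fin$ is composition of spans, with $\iota_{[p,p']}=\iota_p\iota_{p'}$. Forgetting $\iota$ thus defines an essentially surjective functor $\Qq^\fin\to\Aa^\fin$ that sends the projections to identities.

A choice of $\iota$ is the same as an equivariant linear isometric embedding into $S\times V$ of the $G$-vector bundle over $S$ with fibers $\bigoplus_{y\in M_s}P_y\times_KW$. As $S$ is compact, there is such an embedding $\iota_1$ for some representation $V'$. Let $S=\Delta^m$ and let $\iota$ be given over the boundary. Extend it to an equivariant fiberwise linear map $b$, and apply the polar retraction to $(b,\delta\iota_1)$. This extends $\iota$ to an embedding into $S\times(V\oplus V')$. By Lemma~\ref{lemma:real}(2), the map
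\[
\colim_n\map(\PP_{G,V_n},\PP_{K,W})\to\Map_{\Aa^\fin}(G,K)
\]
is an equivalence. So $\Aa^\fin$ is also the localization of $\Qq^\fin$ at the projections, by Lemma~\ref{lemma:loc}.
\end{proof}

\begin{thm}\label{thm:ucom}
There is an equivalence $\UCom\simeq\Fun^\times((\Aa^\fin)^\op,\Spc)$.
\end{thm}
\begin{proof}
The subcategory of Proposition~\ref{prop:fin} is closed under finite coproducts. We thus have a restricted Yoneda functor $\Phi\colon\UCom\to\Fun^\times((\Aa^\fin)^\op,\Spc)$ with a left adjoint $L$, see \cite[\S5.5.8]{HTT}. It is given by $(\Phi R)(G)=\colim_nR(V_n)^G$, so it is conservative. It remains to show that the unit is an equivalence.

This is clear on representables. An arbitrary coproduct of representables is the filtered colimit of its finite subcoproducts, and $L$ sends it to $\PP_{K,W}$ for a possibly infinite family. By \eqref{eq:P}, the space $\PP_{K,W}(V)^G$ is the filtered union of the corresponding spaces for finite subfamilies, and each of these is open and closed. So $\Phi$ preserves this filtered colimit, and the unit is an equivalence on coproducts of representables. Every product-preserving presheaf is a geometric realization of such coproducts \cite[Lemma~5.5.8.14]{HTT}. It therefore suffices to show that $\Phi$ preserves $\Delta^\op$-indexed colimits.

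Represent a simplicial object of $\UCom$ by a Reedy cofibrant simplicial ultra-commutative monoid $R_\bullet$, see \cite[\S7.9]{Cis}. Its colimit is the geometric realization, which commutes with $R\mapsto R(V)^G$. The degeneracies of $R_\bullet$ are cofibrations, and hence h-cofibrations of orthogonal spaces. So the degeneracies of each $R_\bullet(V)^G$ are closed cofibrations, and its realization is its homotopy colimit. Passing to the colimit over an exhaustive sequence completes the proof.
\end{proof}

\begin{thebibliography}{CMNN24}

\bibitem[Bar17]{Bar} C.~Barwick, \emph{Spectral Mackey functors and equivariant algebraic $K$-theory (I)}, Adv. Math. \textbf{304} (2017), 646--727.

\bibitem[BK26]{BK} K.~Blakey and L.~Keenan, \emph{A homotopy coherent Pontryagin--Thom isomorphism}, arXiv:2607.01482.

\bibitem[Blu06]{Blu} A.~J. Blumberg, \emph{Continuous functors as a model for the equivariant stable homotopy category}, Algebr. Geom. Topol. \textbf{6} (2006), 2257--2295.

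\bibitem[BL26]{BL} E.~Brink and T.~Lenz, \emph{Global $\infty$-categories and global Thom spectra}, arXiv:2608.28504.

\bibitem[Cis19]{Cis} D.-C. Cisinski, \emph{Higher categories and homotopical algebra}, Cambridge Stud. Adv. Math. 180, Cambridge University Press, 2019.

\bibitem[CMNN24]{CMNN} D.~Clausen, A.~Mathew, N.~Naumann, and J.~Noel, \emph{Descent and vanishing in chromatic algebraic $K$-theory via group actions on ring spectra}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024).

\bibitem[Cno23]{Cno} B.~Cnossen, \emph{Twisted ambidexterity in equivariant homotopy theory}, arXiv:2303.00736.

\bibitem[CLL23]{CLL1} B.~Cnossen, T.~Lenz, and S.~Linskens, \emph{Parametrized stability and the universal property of global spectra}, arXiv:2301.08240.

\bibitem[CLL24]{CLL2} B.~Cnossen, T.~Lenz, and S.~Linskens, \emph{Parametrized higher semiadditivity and the universality of spans}, arXiv:2403.07676.

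\bibitem[Dol74]{Dol74} A.~Dold, \emph{The fixed point index of fibre-preserving maps}, Invent. Math. \textbf{25} (1974), 281--297.

\bibitem[Dol76]{Dol76} A.~Dold, \emph{The fixed point transfer of fibre-preserving maps}, Math. Z. \textbf{148} (1976), 215--244.

\bibitem[EHK{\textsuperscript{+}}21]{EHKSY} E.~Elmanto, M.~Hoyois, A.~A. Khan, V.~Sosnilo, and M.~Yakerson, \emph{Motivic infinite loop spaces}, Camb. J. Math. \textbf{9} (2021); arXiv:1711.05248.

\bibitem[GM24]{GM} B.~Guillou and J.~P. May, \emph{Models of $G$-spectra as presheaves of spectra}, Algebr. Geom. Topol. \textbf{24} (2024).

\bibitem[Len22]{Len} T.~Lenz, \emph{Global homotopy theory via spectral Mackey functors}, arXiv preprint, first version 2022.

\bibitem[LMS86]{LMS} L.~G. Lewis, J.~P. May, and M.~Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[LNP22]{LNP} S.~Linskens, D.~Nardin, and L.~Pol, \emph{Global homotopy theory via partially lax limits}, arXiv:2206.01556.

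\bibitem[Lur09]{HTT} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170, Princeton University Press, 2009.

\bibitem[Lur18]{SAG} J.~Lurie, \emph{Spectral algebraic geometry}, manuscript, 2018.

\bibitem[Sch75]{Schwarz} G.~W. Schwarz, \emph{Smooth functions invariant under the action of a compact Lie group}, Topology \textbf{14} (1975), 63--68.

\bibitem[Sch18]{Sch18} S.~Schwede, \emph{Global homotopy theory}, New Math. Monogr. 34, Cambridge University Press, 2018.

\bibitem[Sch22]{Sch22} S.~Schwede, \emph{Global stable splittings of Stiefel manifolds}, Doc. Math. \textbf{27} (2022); arXiv:2106.02379.

\bibitem[SS03]{SS} S.~Schwede and B.~Shipley, \emph{Stable model categories are categories of modules}, Topology \textbf{42} (2003), 103--153.

\bibitem[Ulr88]{Ulr} H.~Ulrich, \emph{Fixed point theory of parametrized equivariant maps}, Lecture Notes in Math. 1343, Springer, 1988.

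\end{thebibliography}

\end{document}
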